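\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Invariant volume forms]{Invariant volume forms for differential equations of arbitrary order with the Painlev\'e property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{34M55 (primary), 14E30, 32H30, 32S65, 34M15 (secondary)}
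\keywords{Painlev\'e property, Jacobi multiplier, Okamoto--Painlev\'e pair, minimal model program}

\begin{document}

\begin{abstract}
We prove a structure theorem for rational differential systems of any order whose movable singularities are poles. Either the general solution is rational in the initial conditions, or the flow preserves a nontrivial algebraic foliation, or it preserves an algebraic volume form. So the existence of an invariant volume form, which for isomonodromy equations comes from their canonical coordinates, is forced by the Painlev\'e property. We assume neither a Lax pair, nor a space of initial conditions, nor any growth condition. The proof combines Nevanlinna theory in the initial conditions with the minimal model program for linear systems of Wronskians.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the geometric structure that the Painlev\'e property imposes on a differential equation. The main source of equations with this property is the theory of isomonodromic deformations. Their phase spaces are moduli spaces of meromorphic connections, which are symplectic \cite{IIS}, \cite{IS}. Komyo--Loray--Saito--Szab\'o \cite{KLSS} constructed birational Darboux coordinates $(q_j,p_j)$ on these spaces in rank two and in any genus, with a view to writing the equations in Hamiltonian form. In particular, such phase spaces carry the algebraic volume form $\bigwedge_j dp_j\wedge dq_j$. We study the converse question: how much of this structure follows from the Painlev\'e property alone?

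In order two the picture is classical. Okamoto \cite{Oka} constructed the spaces of initial conditions of the six Painlev\'e equations. Each of them is the complement of an anticanonical divisor in a rational surface, and this is the starting point of the classifications by Sakai \cite{Sak} and Saito--Takebe--Terajima \cite{STT}. Guillot--Rebelo \cite{GR} treated autonomous vector fields on surfaces. In higher order there are lists for particular shapes of equations (see \cite{Cha}, \cite{Cos}, for example). We know of no general structure theorem in the literature. One obstacle is that resolution of singularities of vector fields is available there only up to dimension three, that is, up to order two (see \cite{MP}, \cite{CS}). Our argument does not use it.

\subsection{Our setting}\label{ss:setting}
Let $\K$ be an algebraically closed subfield of the ring $\C\{t-t_0\}$ of convergent germs, stable under $d/dt$. A \emph{differential system of order $n\geq1$} is a finitely generated extension $F$ of $\K$ of transcendence degree $n$, with a derivation $D$ extending $d/dt$. Every algebraic differential system is of this kind. Indeed, it is defined over $\K=\overline{k_0(t)}$ for some countable algebraically closed field $k_0\subset\C$, and we may take any $t_0\in\C\setminus k_0$.

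Let $X$ be a smooth projective model of $F$ over $\K$. It defines a smooth projective family $(X_t)$ over a small disc around $t_0$, and $D$ defines a rational vector field lifting $d/dt$. We denote by $\varphi_t$ the flow from time $t_0$ to time $t$.

\begin{definition}\label{def:main}
\begin{itemize}
\item[(i)] The system has the {\rm Painlev\'e property} if there are a disc $\mathbb D\ni t_0$ and a dense Zariski open set $U_0\subset X_{t_0}$ such that every solution starting in $U_0$ extends meromorphically to $\mathbb D$.
\item[(ii)] It is {\rm classical} if $\varphi_t$ is a birational map $X_{t_0}\dashrightarrow X_t$ for all $t$ near $t_0$.
\item[(iii)] It is {\rm imprimitive} if there is an algebraic foliation on $X_{t_0}$, of rank between $1$ and $n-1$, which $\varphi_t$ carries to an algebraic foliation on $X_t$ for all $t$ near $t_0$. Otherwise it is {\rm primitive}.
\end{itemize}
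\end{definition}

Condition (i) is local in time. Away from the fixed singularities, it follows from the usual requirement that all movable singularities be poles, and from the geometric Painlev\'e property of \cite{IIS}. Classical systems are integrated by linear equations and abelian functions \cite{Pai}, \cite{Ume}.

\subsection{Invariant volume forms}
Let $\Omega=\Omega^1_{F/\K}$. The Lie derivative $\mathcal L(f\,dg)=Df\,dg+f\,d(Dg)$ acts on $\Omega$ and on its tensor powers. Our main result is the following.

\begin{thmA}[Theorem \ref{thm:main} below]\label{thmA}
Let $(F,D)$ be a primitive, nonclassical system of order $n$ with the Painlev\'e property. Assume that $X$ is uniruled or has nonnegative Kodaira dimension. Then there are $m\geq1$ and a nonzero rational pluricanonical form $\sigma\in(\bigwedge^n\Omega)^{\otimes m}$ such that
$$
\mathcal L\sigma=c(t)\,\sigma,\qquad c(t)\in\K .
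$$
The form $\sigma$ is unique up to powers and factors in $\K$. If $X$ is uniruled, then it is rationally connected.
\end{thmA}

So the flow preserves the volume form $e^{-\int c/m}\sigma^{1/m}$. The assumption on $X$ holds for every rational system. For general $X$ it is the nonvanishing conjecture, a proof of which is announced in \cite{OAI}; we do not use that work. In coordinates we obtain a necessary condition for the Painlev\'e property in every order.

\begin{thmA}[Section \ref{sec:app} below]\label{thmB}
Let $dx_i/dt=R_i(t,x)$, $1\leq i\leq n$, with $R_i\in\K(x)$, be primitive, nonclassical, and have the Painlev\'e property. Then it has a Jacobi last multiplier $M\neq0$, that is,
$$
\partial_tM+\sum_i\partial_{x_i}(MR_i)=0,
$$
such that a power of $M$ is rational in $x$. If the $R_i$ are polynomials in $x$ and there is no invariant hypersurface in $\mathbb A^n_\K$, then $\sum_i\partial R_i/\partial x_i$ depends only on $t$.
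\end{thmA}

For $n=2$ a volume form is a symplectic form. For $n>2$ we do not prove that there is an invariant symplectic form. We also do not classify the imprimitive systems.

\subsection{The method}
A nonclassical flow has an essential singularity in the initial conditions. Nevanlinna theory near it defines a degree function $\alpha$ on $F$, for which $D$ behaves like a regular vector field on a compact variety. This is in the spirit of Carlson--Griffiths \cite{CG} and of McQuillan's tautological inequality \cite{McQ}. Wronskians give linear systems of arbitrarily large algebraic degree and bounded $\alpha$-degree, and we run the minimal model program for their adjoints. The main new point, Theorem \ref{thm:adj}, bounds the poles of $D$ along the divisors which survive. It leads to a bounded family of models on which $D$ has bounded degree and some volume form is almost invariant. A gap principle makes the invariance exact.

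Our use of slopes and jets follows Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP}. Adjoint divisors were applied to foliated surfaces by Pereira--Svaldi \cite{PS} and Spicer--Svaldi \cite{SS}. Lemma \ref{lem:mero} is a variant of the determinant criteria for meromorphy of Hadamard and Dwork \cite{Dw}.

\subsection{The organization of this paper}
Section \ref{sec:deg} introduces degrees and the semi-invariants of a foliation. The degree $\alpha$ is constructed in Section \ref{sec:nev}, which is the only place where the Painlev\'e property is used directly. Section \ref{sec:wr} treats the Wronskian linear systems, and Section \ref{sec:mmp} the resulting Mori fiber spaces. Theorem \ref{thmA} is proved in Section \ref{sec:vol}. Section \ref{sec:app} contains the proof of Theorem \ref{thmB} and examples.

\section{Degrees and semi-invariants}\label{sec:deg}

A \emph{model} is a smooth projective model of $F$ over $\K$, unless we say otherwise. We identify a divisor with its pull-backs to higher models. The symbol $C_n$ denotes positive constants depending only on $n$.

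For a prime divisor $E$ on a model, let $\pi(E)\geq0$ be the order of the pole of $D$ along $E$. We call $E$ \emph{polar} if $\pi(E)>0$, that is, if $D$ does not preserve the local ring $\cO_E$. We have
\begin{equation}\label{eq:ordD}
\ord_E(Df)\geq\ord_E(f)-\pi(E)-1 .
\end{equation}
Let $Z$ be the reduced sum of the polar divisors of a model. We choose $X$ so that $Z$ has simple normal crossings. A model is \emph{good} if it dominates $X$ and has the same property. We fix an effective very ample divisor $A$ on $X$ and set $V=H^0(X,A)\subset F$.

\subsection{Degrees}
\begin{definition}
A {\rm degree} $\gamma$ assigns a real number to each divisor on each model. It is required to be additive, compatible with pull-backs, zero on principal divisors and nonnegative on effective divisors.
\end{definition}

On each model a degree is a movable curve class. So Harder--Narasimhan filtrations exist, and maximal slopes are additive under tensor products \cite{GKP}.

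Let $W\subset F$ be a finite dimensional $\K$-subspace containing $1$. We write $(W)$ for its divisor of poles on a model where $W$ has no base points. This divisor is nef. We set $\gamma(W)=\gamma((W))$ and $\gamma(f)=\gamma(\K+\K f)$. For an $F$-subspace $S\subset\Omega$ and a given model, we set $\deg_\gamma S=\gamma(\dv\omega)$. Here $\omega$ generates $\det S$, and $\dv\omega$ is its divisor as a rational differential form. This is the degree of the saturated subsheaf defined by $S$, and it may depend on the model. We call $S$ a \emph{foliation} if it is integrable and $1\leq\dim S\leq n-1$.

Consider a covering family of curves on a normal projective model $Y$, whose general member avoids any given subset of codimension two. It defines a degree $\gamma(L)=\sum_Ee(E)\operatorname{mult}_EL$ on the models dominating $Y$. Here $E$ runs over the prime divisors of $Y$, and $e(E)$ is the intersection number with the curves. Positive multiples of such degrees are called \emph{geometric}. For them we set $\pi(\gamma)=\sum_Ee(E)\pi(E)$. We denote by $\gamma_0$ the geometric degree $A^{n-1}$ on $X$.

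\subsection{Semi-invariants}
Let $S$ be a foliation and let $\omega$ generate $\det S$. Take the relation of least order
$$
\mathcal L^\rho\omega+a_1\mathcal L^{\rho-1}\omega+\dots+a_\rho\omega=0,\qquad a_i\in F .
$$
We have $\rho\leq2^n$. With $\mathcal L'=\mathcal L+a_1/\rho$ it becomes
\begin{equation}\label{eq:semi}
\mathcal L'^\rho\omega+b_2\mathcal L'^{\rho-2}\omega+\dots+b_\rho\omega=0 .
\end{equation}
The $b_i$ are universal differential polynomials in the $a_j$, and they do not change when $\omega$ is rescaled. They are the classical semi-invariants of a linear differential operator. We call them the \emph{semi-invariants of $S$}.

\begin{lem}\label{lem:prim}
Assume that the system is primitive.
\begin{enumerate}
\item Every foliation has a semi-invariant which is not in $\K$.
\item If $f\in F\setminus\K$, then $f,Df,\dots,D^{n-1}f$ are algebraically independent over $\K$.
\end{enumerate}
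\end{lem}

\begin{proof}
(1) Suppose that all $b_i$ lie in $\K$. Pull-back by the flow turns $\mathcal L$ into $\partial_t$. Near a general point choose $\mu\neq0$ with $\partial_t\mu/\mu=\varphi_t^*a_1/\rho$. By \eqref{eq:semi}, $\xi(t)=\mu\,\varphi_t^*\omega$ satisfies a scalar linear equation whose coefficients are holomorphic functions of $t$ alone. Hence $\xi(t_0)=\sum_je_j(t)\partial_t^j\xi(t)$ for some holomorphic functions $e_j(t)$. So the rational form $\sum_je_j(t)\mathcal L'^j\omega$ on $X_t$ pulls back to a nonzero multiple of $\omega|_{X_{t_0}}$. This contradicts primitivity.

(2) Otherwise $f$ generates a differential subfield $F_1$ of transcendence degree between $1$ and $n-1$. The foliation $F\cdot dF_1$ has $\rho=1$, which contradicts (1).
\end{proof}

\begin{definition}
Let $c\geq0$. A degree $\gamma$ is {\rm $c$-controlled} if
$$
\gamma(Df)\leq2\gamma(f)+c,\qquad \deg_\gamma S\leq c,\qquad \gamma(b_i)\leq C_n(c-\deg_\gamma S)
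$$
for every $f\in F$ and every foliation $S$ with semi-invariants $b_i$, on all models dominating a fixed one.
\end{definition}

Here $C_n$ is fixed once and for all, large enough for Lemma \ref{lem:geom} and Proposition \ref{prop:alpha}. The conditions are preserved under nonnegative linear combinations of pairs $(\gamma,c)$.

\begin{lem}\label{lem:geom}
Let $\gamma$ be a geometric degree with $\mu_{\max}(\Omega^1)\leq\mu$, where $\mu\geq0$. Then $\gamma$ is $C_n(\pi(\gamma)+\mu)$-controlled.
\end{lem}

\begin{proof}
The first two inequalities are immediate. The element $w=\omega\wedge\mathcal L\omega\wedge\dots\wedge\mathcal L^{\rho-1}\omega$ of $\bigwedge^\rho(\bigwedge^{\dim S}\Omega)$ is multiplied by $f^\rho$ when $\omega$ is multiplied by $f$. So $z_E=\ord_Ew-\rho\ord_E\omega+\rho^2\pi(E)$ is independent of the choice of $\omega$. If we take $\ord_E\omega=0$, then $\ord_E\mathcal L^j\omega\geq-2j\pi(E)$. Hence $z_E\geq0$. By Cramer's rule and \eqref{eq:ordD}, the $a_i$, and then the $b_i$, have poles of order at most $C_n(z_E+\pi(E))$ along $E$. Finally,
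$$
\sum_Ee(E)z_E\leq\rho n\mu-\rho\deg_\gamma S+\rho^2\pi(\gamma).\qedhere
$$
\end{proof}

\section{The Nevanlinna degree}\label{sec:nev}

In this section the system has the Painlev\'e property and is not classical.

\subsection{An essential singularity}
We use two theorems from \cite{Siu}. Rothstein's theorem says that a meromorphic function on a product of a domain and a disc extends to a larger disc if it does so on every slice. Levi's theorem says that a meromorphic function on a product of a domain and an annulus extends across the inner disc if it does so on a set of slices not contained in countably many hypersurfaces.

By the first theorem, the flow is a meromorphic map $\Phi$ on $\mathbb D\times U_0$. Suppose that it extends near one point of $\{t_0\}\times E$ for each divisor $E$ in $X_{t_0}\setminus U_0$. By the second theorem, and by extension in codimension two, it extends to $\mathbb D\times X_{t_0}$. Then $\varphi_t$ is rational and generically injective, so the system is classical.

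Hence $\Phi$ fails to extend at some point $(t_0,x_0)$, where $x_0$ is a general point of a boundary divisor. Take local coordinates $\zeta_0=t-t_0,\zeta_1,\dots,\zeta_n$ there, with boundary $\zeta_n=0$. We consider germs of meromorphic functions on small polydiscs minus $\{\zeta_n=0\}$. Each of them is a quotient $g/h$ of coprime holomorphic functions. Pull-back by $\Phi$ embeds $F$ in this field. We write it as $f\mapsto\hat f$; it turns $D$ into $\partial_t$.

For a nonzero holomorphic tuple $\mathbf h$, let $M_{\mathbf h}(y)$ be the mean of $\log\|\mathbf h\|$ on the torus $|\zeta_j|=e^{y_j}$. This function is convex, so $M_{\mathbf h}(y)\geq-O(|y|)$. For a meromorphic $f=g/h$ we write $T_f=M_{(g,h)}$. Let $T=M_{\mathbf h}$, where $\mathbf h$ is a basis of $\hat V$ multiplied by its least common denominator.

We claim that $T(y)/|y|$ is unbounded on every orthant $\{y_j<-i\}$. Otherwise, fix $y_0,\dots,y_{n-1}$. By convexity and monotone convergence, each element of $\hat V$ has characteristic $O(|y_n|)$ on almost every $\zeta_n$-disc over the corresponding torus. It is then meromorphic at $\zeta_n=0$ on these discs, and Levi's theorem extends $\Phi$. This is a contradiction.

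So there are points $y^i$, with all coordinates tending to $-\infty$, such that $T_i:=T(y^i)$ satisfies
$$
|y^i|=o(T_i),\qquad T\leq2T_i\ \text{ on }\ Q_i(2),\qquad\text{where } Q_i(a):=\{\|y-y^i\|_\infty\leq a/T_i\}.
$$
Indeed, if the second condition fails, we move to a point of the cube where $T$ has doubled. The displacements form a geometric series and $T$ is continuous, so this process stops.

Let $\mu_i^a$ be the normalized Lebesgue measure, in the variables $\log\zeta_j$, on the union of the tori over $Q_i(a)$. Fix a nonprincipal ultrafilter, and define along it
$$
\fm(u)=\lim\frac1{T_i}\int u\,d\mu_i^1,\qquad \fn(\dv h)=\fm(\log|h|).
$$
The lower bound for $M_h$ shows that $\fn$ is well defined and nonnegative on effective divisors. Let $\cM$ be the set of germs $f$ with $\sup_{Q_i(a)}T_f=O(T_i)$ for all $a<2$. It is a field containing $\hat F$. For a nonzero tuple $\mathbf f$ in $\cM$ we set
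$$
\mathrm h(\mathbf f)=\fm(\log\|\mathbf f\|)-\fn(\min_j\dv f_j)\geq0 .
$$
This number does not change when $\mathbf f$ is rescaled.

\begin{lem}\label{lem:log}
The field $\cM$ is stable under each $\partial=\partial/\partial\zeta_j$, and $\fm(\log^+|\partial f/f|)=0$ for $f\in\cM^*$.
\end{lem}

\begin{proof}
Let $u=\log|f|=\log|g|-\log|h|$ and $a<a'<2$. Let $\Delta_j$ be the Laplacian in the variable $\log\zeta_j$. Green's formula on discs of radius comparable to $1/T_i$ gives
$$
\int|\zeta_j\,\partial f/f|\,d\mu_i^a\leq C\,T_i\int|u|\,d\mu_i^{a'}+C\,T_i^{-1}\int|\Delta_ju|\,d\mu_i^{a'} .
$$
The first integral on the right is $O(T_i)$. The second is at most the mean of $\partial_{y_j}^2(M_g+M_h)$ over $Q_i(a')$. This is $O(T_i^3)$, since $M_g$ and $M_h$ are convex and $O(T_i)$ on a larger cube. By concavity of the logarithm,
$$
\int\log^+|\partial f/f|\,d\mu_i^a=O(\log T_i+|y^i|)=o(T_i).
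$$
The denominator of $\partial f$ divides $h^2$. So the mean of $T_{\partial f}$ on $Q_i(a)$ is $O(T_i)$. By convexity the same bound holds for its supremum on smaller cubes.
\end{proof}

We call a function $\Lambda$ \emph{negligible} if $\fm(\log^+|\Lambda|)=0$. By Lemma \ref{lem:log}, polynomials in logarithmic derivatives of elements of $\cM$, and in their derivatives, are negligible.

\subsection{The degree $\alpha$}
Let $G$ be a divisor on a model. Let $\lambda_G=-\log\|s_G\|$ be a Weil function for $G$ on the corresponding family over a small closed disc. We set
$$
\alpha(G)=\fm(\lambda_G\circ\Phi)+\fn(\Phi^*G).
$$
We have $\alpha(W)=\mathrm h(\hat W)$, and $\alpha$ vanishes on principal divisors. So $\alpha$ is finite and is a degree. Moreover $1\leq\alpha(A)\leq2$. For a form $\omega$, we denote by $\hat\omega$ the tuple of coefficients of $\varphi_t^*\omega$ with respect to $d\zeta_1,\dots,d\zeta_n$.

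\begin{prop}\label{prop:alpha}
\begin{enumerate}
\item The degree $\alpha$ is $0$-controlled.
\item Let $X'$ be a good model and $0\leq b\leq1/2$ rational. Then $\alpha(K_{X'}+bZ)\leq0$. If a $q$-canonical form $\sigma\neq0$ satisfies $\dv\sigma+qbZ+G\geq0$ with $G\geq0$, then $\mathrm h(1,\hat\sigma)\leq\alpha(G)$.
\item For any pluricanonical form $\sigma\neq0$ we have $\alpha(\mathcal L\sigma/\sigma)\leq2\,\mathrm h(1,\hat\sigma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We cover the family by finitely many compact sets, each with bounded relative coordinates $z_1,\dots,z_n\in F$.

(1) The inequality $\alpha(Df)\leq2\alpha(f)$ follows from Lemma \ref{lem:log}. Let $\omega$ generate $\det S$ and set $G=\dv\omega$. In the coordinates $z_j$ we see that $\|\hat\omega\|\leq e^{-\lambda_G}\Lambda$ with $\Lambda$ negligible. Also each entry of $\hat\omega$ has divisor at least $\Phi^*G$. Hence
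$$
0\leq\mathrm h(\hat\omega)\leq-\deg_\alpha S .
$$
Choose $\rho$ entries of $\hat\omega$ whose Wronskian $w$ with respect to $t$ is nonzero. The operator $\partial_t^\rho+\sum\hat a_i\partial_t^{\rho-i}$ annihilates them. So it is a product of factors $\partial_t-\partial_t\log(w_j/w_{j-1})$, where the $w_j$ are the partial Wronskians. Therefore the $\hat b_i$ are negligible. To bound their poles, we divide $\hat\omega$ by a function $u$ whose divisor is the minimum of the divisors of its entries. By Cramer's rule the poles of $\hat b_i$ are at most $C_n\dv(w/u^\rho)$. Since $|w|\leq\|\hat\omega\|^\rho\Lambda$, we have $\fn(\dv(w/u^\rho))\leq\rho\,\mathrm h(\hat\omega)$. This proves (1).

(2) Let $\dv\sigma+qbZ+G\geq0$, with $G$ of arbitrary sign. We take the $z_j$ adapted to $Z$. Apart from $G$, the form $\sigma$ has at most logarithmic poles. So $|\hat\sigma|\leq e^{\lambda_G}\Lambda$.

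We claim that $\dv\hat\sigma\geq-\Phi^*G$. Let $\Sigma$ be an irreducible hypersurface in the source, and let $e$ be the multiplicity of $\Phi^*Z$ along it. The Jacobian of $\Phi$ vanishes along $\Sigma$ to order at least $e-1$. This is at least $be$ when $e\geq2$. When $e=1$ the Jacobian also vanishes. Otherwise $\Phi$ would be a local biholomorphism there, and $D=\Phi_*\partial_t$ would be holomorphic at a point of $Z$. This proves the claim.

The two estimates give the second assertion. They also give $0=\fm(\log|\hat\sigma|)-\fn(\dv\hat\sigma)\leq\alpha(G)$. Taking $G=-\dv\sigma-qbZ$, we get the first assertion.

(3) The function $\partial_t\hat\sigma/\hat\sigma$ is negligible. It has at most simple poles, at the zeros and poles of $\hat\sigma$.
\end{proof}

The next lemma is our gap principle.

\begin{lem}\label{lem:gap}
Assume that the system is primitive. For $f\in F\setminus\K$, let $L_f$ be the divisor of poles of the span of $1,f,\dots,D^{n-1}f$. Then $L_f$ is nef and big, and $\gamma(L_f)\leq C_n(\gamma(f)+c)$ for every $c$-controlled $\gamma$. For every nef divisor $G$ we have
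$$
\alpha(G)\leq C_n\,(G\cdot L_f^{n-1})\,\alpha(f).
$$
In particular, $\alpha(f)$ has a positive lower bound depending only on an upper bound for $\gamma_0(f)$.
\end{lem}

\begin{proof}
Lemma \ref{lem:prim} gives $L_f^n\geq1$, and $\gamma(L_f)\leq\sum_j\gamma(D^jf)$. By Siu's inequality \cite[Theorem 2.2.15]{Laz}, the divisor $n(G\cdot L_f^{n-1})L_f-G$ is pseudoeffective. We apply $\alpha$ to it. For the last assertion, take $G=A$ and use the Khovanskii--Teissier inequality $A\cdot L_f^{n-1}\leq\gamma_0(L_f)^{n-1}$.
\end{proof}

\section{Wronskian linear systems}\label{sec:wr}

\subsection{Definition of the linear systems}
Let $f_0=1,f_1,\dots,f_N$ be a basis of $V$. For $f\in F$ we set $c_j(f)=D^jf/j!$, with $c_j(f)=0$ for $j<0$. The map $f\mapsto f^\sharp=\sum_jc_j(f)s^j$ is a ring homomorphism $F\to F[[s]]$. For $J\geq1$ consider the linear map
\begin{equation}\label{eq:toep}
F[s]/(s^J)\longrightarrow\bigl(F[s]/(s^J)\bigr)^{N+1},\qquad g\longmapsto(gf_a^\sharp)_a .
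\end{equation}
Its maximal minors are
$$
\Delta=\det\bigl(c_{i_\nu-l}(f_{a_\nu})\bigr)_{1\leq\nu\leq J,\ 0\leq l<J},\qquad 0\leq i_\nu<J .
$$
We call $J$ the \emph{size} and $w=\sum i_\nu-J(J-1)/2$ the \emph{weight} of $\Delta$. They have the following properties.
\begin{itemize}
\item[(a)] $\Delta$ is homogeneous of degree $J$ in the $c_j(f_a)$, and the indices $j$ in each monomial add up to $w$.
\item[(b)] If all $f_a^\sharp$ are multiplied by one series $u$, then $\Delta$ is multiplied by $u(0)^J$.
\item[(c)] A product of two minors is a minor, and sizes and weights add up.
\end{itemize}
For (c), increase the indices $i_\nu$ of the second minor by the size of the first. The resulting matrix is block triangular.

\begin{definition}
For an integer $p\geq0$, let $V_{J,p}\subset F$ be the $\K$-span of the minors of size $J$ and weight at most $pJ$. We set $H_{J,p}=\frac1J(V_{J,p})$.
\end{definition}

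Since $V_{J,p}\supset V^J$, the $\Q$-divisor $H_{J,p}$ is semiample and big, and $H_{J,p}\geq A$. By (c), it increases when $J$ is replaced by a multiple. For fixed $p$ we write
$$
u_J(E)=\operatorname{mult}_E(H_{J,p}-A),\qquad u(E)=\sup_Ju_J(E).
$$
By (a) and \eqref{eq:ordD} we have $u(E)\leq p(\pi(E)+1)$. If $E$ is not polar, then $u(E)=0$. To see this, use (b) to divide $V$ by an element of least order along $E$. In all cases
\begin{equation}\label{eq:u}
0\leq u_J(E)\leq u(E)\leq2p\,\pi(E).
\end{equation}
In the situation of Section \ref{sec:nev} we also have
\begin{equation}\label{eq:alphaH}
\alpha(H_{J,p})\leq\alpha(A).
\end{equation}
Indeed, (a) gives $|\hat\Delta|\leq\|\hat V\|^J\Lambda$ with $\Lambda$ negligible. By (b), the poles of $\hat\Delta$ are at most $J$ times those of $\hat V$.

\subsection{The formal flow along a divisor}
Fix $p\geq1$ and a prime divisor $E$. Let $F_E$ be the completion of $F$ for $|f|=e^{-\ord_Ef}$. For $0<r<1$, let $\cA_r$ be the ring of series $g=\sum g_js^j$ over $F_E$ with $|g_j|r^j\to0$. It is a principal ideal domain, with the multiplicative norm $|g|_r=\max|g_j|r^j$. For a finite dimensional $\K$-space of functions, $\|\cdot\|$ and $\|\cdot\|_r$ denote the maximum of the norms of its elements.

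\begin{lem}\label{lem:mero}
For each $\epsilon>0$ there are $r<1$ and $g\in\cA_r$, with $g(0)=1$ and $gV^\sharp\subset\cA_r$, such that
$$
\log\frac{\|gV^\sharp\|_r}{\|V\|}+p\log\frac1r\leq u(E)+\epsilon .
$$
\end{lem}

\begin{proof}
To each nonzero minor we attach the point $(w/J,\ \frac1J\log|\Delta|-\log\|V\|)$. By (c), the set of these points is closed under rational convex combinations. It contains the origin. So the supremum of the second coordinate, over the points with first coordinate at most $x$, is a nondecreasing concave function of $x>0$. Its value at $p$ is $u(E)$. A supporting line at $p$ gives $r_0\leq1$ and $c\geq0$ with $c+p\log(1/r_0)=u(E)$ and
\begin{equation}\label{eq:minors}
|\Delta|\,r_0^w\leq\|V\|^Je^{Jc}\qquad\text{for all minors.}
\end{equation}

On $F_E[s]/(s^J)$ we compare the norm $|g|_{r_0}$ with the norm $\max_a|gf_a^\sharp|_{r_0}/\|V\|$. Let $d_J$ be the least value of the second norm on elements with $g(0)=1$. Then $1\leq d_1\leq d_2\leq\cdots$. Filtering by powers of $s$, we see that the ratio of the induced norms on the determinant line is $d_1\cdots d_J$. By \eqref{eq:toep}, this ratio is also the maximum of $|\Delta|r_0^w/\|V\|^J$ over the minors of size $J$. So \eqref{eq:minors} gives $d_J\leq e^c$ for all $J$.

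The elements $g$ with $g(0)=1$ and second norm at most $e^c$ therefore form a nonempty coset of a finitely generated module over the valuation ring of $F_E$. Such modules are linearly compact, so the inverse limit over $J$ is nonempty. An element $g$ of it has the required properties for $r<r_0$ close to $r_0$.
\end{proof}

\subsection{Poles along the divisors which survive adjunction}
The following result is purely algebraic. The idea is that a pole of $D$ which the Wronskians do not detect forces all adjoint forms to vanish.

\begin{thm}\label{thm:adj}
Let $X'$ be a good model on which $V_{J,p}$ has no base points. Let $0<b\leq1/2$ and $\tau>0$ be rational. Let $\sigma\neq0$ be a $q$-canonical form such that
$$
\dv\sigma+q(bZ+\tau H_{J,p})\geq0 .
$$
If a prime divisor $E$ of $X'$ is not a component of this effective divisor, then
$$
b\,\pi(E)\leq\frac{u(E)}p+\tau\bigl(u(E)-u_J(E)\bigr).
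$$
\end{thm}

\begin{proof}
We may assume that $E$ is polar and that $qb$ and $q\tau/J$ are integers. Take $\epsilon,r,g$ as in Lemma \ref{lem:mero}. Since $V$ generates $F$, the map $\sharp$ embeds $F$ in the fraction field of $\cA_r$. It sends $\K^*$ to units of norm $1$. We have $c_j(f)^\sharp=\partial_s^jf^\sharp/j!$, and $\partial_s$ has norm at most $1/r$. So (a) and (b) give $g^JV_{J,p}^\sharp\subset\cA_r$ and
\begin{equation}\label{eq:VJ}
\|g^JV_{J,p}^\sharp\|_r\leq\|gV^\sharp\|_r^J\,r^{-pJ}\leq\|V_{J,p}\|\,e^{J(u(E)-u_J(E)+\epsilon)} .
\end{equation}

Let $x_1,\dots,x_n$ be \'etale coordinates at the generic point of $E$, with $E=\{x_1=0\}$. We set $\partial_1=x_1\partial/\partial x_1$ and $\partial_i=\partial/\partial x_i$ for $i>1$. Write $D=D_0+\sum v_i\partial_i$, where $D_0$ extends $d/dt$ and kills the $x_i$. The derivations $D_0$ and $\partial_i$ have norm at most $1$ on $F_E$, and $\max|v_i|\geq e^{\pi(E)}$. We let them act on series coefficientwise. The maps $f\mapsto\partial_if^\sharp$ are derivations along $\sharp$ which vanish on $\K$. So for $\sigma=f\,(dz_1\wedge\dots\wedge dz_n)^q$, the series
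$$
\lambda=f^\sharp\det(\partial_iz_j^\sharp)^q
$$
does not depend on the choice of the $z_j$. The assumption on $E$ says that
\begin{equation}\label{eq:lambda0}
|\lambda(0)|=e^{-q(1-b)}\|V_{J,p}\|^{q\tau/J}.
\end{equation}

First we show that $\lambda g^{q\tau}\in\cA_r$. A maximal ideal of $\cA_r$ induces, through $\sharp$, a possibly trivial valuation on $F$. Choose coordinates $z_j$ at its center on $X'$, adapted to $Z$, such that $z_1,\dots,z_l$ define the center. Let $e$ be the sum of the orders of $z_1^\sharp,\dots,z_l^\sharp$. The determinant above has order at least $\max(e-1,0)$. This compensates for the poles along $bZ$ unless $e=1$. If $e=1$, the center is a prime divisor, and its local ring is the valuation ring. This ring is stable under $D$, because the local rings of $\cA_r$ are stable under $\partial_s$. So the center is not a component of $Z$. In all cases the pole of $\lambda$ is at most $q\tau/J$ times that of $V_{J,p}^\sharp$, and it is cancelled by $g^{q\tau}$.

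Next we estimate $|\lambda|_r$. Choose coordinates $z_j$ adapted to $Z$ at the center of the absolute value $f\mapsto|f^\sharp|_r$. Then
$$
|\lambda|_r\leq\|V_{J,p}^\sharp\|_r^{q\tau/J}\,\bigl|\det(\partial_iz_j^\sharp/z_j^\sharp)\bigr|_r^q .
$$
All entries of this matrix have norm at most $1$. The coefficientwise action of $D$ on $z^\sharp$ equals $\partial_sz^\sharp$. Hence
$$
\sum_iv_i\,\partial_iz_j^\sharp/z_j^\sharp=(\partial_s-D_0)z_j^\sharp/z_j^\sharp ,
$$
and the right hand side has norm at most $1/r$. A row operation now bounds the determinant by $e^{-\pi(E)}/r$.

We combine these estimates with \eqref{eq:VJ}, \eqref{eq:lambda0} and $|\lambda(0)|\leq|\lambda g^{q\tau}|_r$. The result is
$$
\pi(E)-(1-b)\leq\log(1/r)+\tau\bigl(u(E)-u_J(E)+\epsilon\bigr).
$$
The left hand side is at least $b\pi(E)$, and $\log(1/r)\leq(u(E)+\epsilon)/p$. Letting $\epsilon\to0$, we obtain the statement.
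\end{proof}

\subsection{Uniform convergence on curves}
Let $U=X\setminus(A\cup Z)$. The elements of $V_{J,p}$ are regular on $U$. For an integral curve $\Gamma\subset X$ meeting $U$, let $d_J(\Gamma)$ be $1/J$ times the degree of the divisor of poles of $V_{J,p}$ on the normalization of $\Gamma$.

\begin{lem}\label{lem:unif}
Given $p$, $d$ and $\epsilon>0$, there is $J$ such that $d_{J'}(\Gamma)\leq d_J(\Gamma)+\epsilon$ for all $J'$ and all such curves $\Gamma$ of degree at most $d$.
\end{lem}

\begin{proof}
The normalized curves form finitely many smooth families over irreducible bases. On each base, $d_J$ is lower semicontinuous and takes its generic value on a dense open set. The generic values increase along multiples of $J$, and they are bounded by \eqref{eq:u}. Choose $J$ for which the generic value is within $\epsilon$ of the supremum. The statement then holds on a dense open set, for $J$ and its multiples. We conclude by Noetherian induction.
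\end{proof}

\section{Mori fiber spaces for the adjoint divisors}\label{sec:mmp}

In this section $X$ is uniruled, and the system is primitive and nonclassical. Then $K_X$ is not pseudoeffective. We fix $b\leq1/2$, with $1/b$ a positive integer, such that $K_X+bZ$ is not pseudoeffective. On each good model we set $B=bZ$ and write $K$ for the canonical divisor. Since $b\leq1/2$, passing to a higher good model adds an effective exceptional divisor to $K+B$.

\begin{prop}\label{prop:mmp}
There is a constant $c_1$ with the following property. For each $p\geq1$ there are $H=H_{J,p}$, a rational number $\tau>0$, a geometric degree $\chi$ and a $q$-canonical form $\sigma_1\neq0$ such that:
\begin{enumerate}
\item $R:=\frac1q\dv\sigma_1+B+\tau H$ is effective on all sufficiently high good models, $\chi(R)=0$, and $\chi(K+B)=-1$;
\item $\chi$ is $c_1$-controlled;
\item $\tau=O(1/p)$ and $\tau\chi(A)\to0$ as $p\to\infty$;
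\item either some foliation has $\chi$-degree $0$, or some subspace $W\ni1$ generating $F$ has $\chi(W)\leq c_1$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the thresholds.} Let $k_J(p)$ be the largest $k$ for which $k(K+B)+H_{J,p}$ is pseudoeffective. It is positive, finite and independent of the good model. It is rational by \cite{BCHM}. We set $k(p)=\sup_Jk_J(p)$. By property (c), the sequence $k(p)$ is concave. Pushing forward to $X$ and using \eqref{eq:u}, we get $k(p)=O(p)$. So $\kappa=\lim k(p)/p$ exists, and $k(p)\geq\kappa p$.

\emph{Step 2: the Mori fiber space.} Fix $p$ and $J$, and set $\tau=1/k_J(p)\leq1/k_1(0)$. Let $X'$ be a good model on which $V_{J,p}$ has no base points. Take a general $\Theta\sim_\Q\tau H$ such that $B+\Theta$ has simple normal crossings and coefficients at most $1/2$. The divisor $K+B+\Theta$ is pseudoeffective and not big, and $\Theta$ is big. By \cite{BCHM} it has a minimal model on which it is semiample. Over its ample model, $K+B\equiv-\Theta$ is not pseudoeffective. So a relative $(K+B)$-minimal model program ends with a Mori fiber space $Y\to Y^\flat$.

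The map $X'\dashrightarrow Y$ extracts no divisor, and $Y$ is $\frac12$-log canonical. The divisor $K_Y+B+\Theta$ is semiample and trivial on the fibers. Its multiples have the same sections as on $X'$. Let $\sigma_1$ be a general section of a sufficiently divisible multiple. Then $R$ contains no polar divisor of $Y$.

By Birkar's theorem \cite{Bir}, the $\frac12$-log canonical Fano varieties of dimension at most $n$ form a bounded family. So a bounded multiple of the anticanonical divisor embeds the general fiber with degree at most $C_n$. Let $\Gamma$ be a general curve section of a general fiber. The number $\ell=-(K_Y+B)\cdot\Gamma$ is a positive multiple of $b$, and $\ell\leq C_n$. Let $\chi$ be the geometric degree defined by $\Gamma/\ell$. Then (1) holds, and $\chi(H)=k_J(p)$.

If $\dim Y^\flat>0$, then the foliation by the fibers has $\chi$-degree $0$. Otherwise the embedding of $Y$ provides $W$. This proves (4). The cotangent sheaf of the fiber becomes globally generated after twisting by $\cO(2)$, and its conormal bundle is trivial. So $\mu_{\max}(\Omega^1)\leq C_n/b$ with respect to $\chi$.

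\emph{Step 3: the poles of $D$.} We set $\psi(p')=\sup_{J'}\chi(H_{J',p'})$. The image of $\Gamma$ in $X$ has degree at most $C_nk(p)$, whatever $J$ is. By Lemma \ref{lem:unif}, we may therefore choose $J$ in advance so that
\begin{equation}\label{eq:psi}
\psi(p)\leq k_J(p)+1/p .
\end{equation}
We apply Theorem \ref{thm:adj} to the polar divisors of $Y$ and sum with the weights $e(E)$. This gives
\begin{equation}\label{eq:pichi}
b\,\pi(\chi)\leq\frac{\psi(p)+\tau}p\leq\frac{k(p)+O(1)}p .
\end{equation}
So $\pi(\chi)$ is bounded, and (2) follows from Lemma \ref{lem:geom}.

\emph{Step 4: linear growth.} Suppose that no polar divisor of $Y$ dominates $Y^\flat$. If $\dim Y^\flat>0$, then $D$ preserves the function field of $Y^\flat$, which contradicts Lemma \ref{lem:prim}. If $Y^\flat$ is a point, then $D$ is regular on the normal projective family defined by $Y$. Its flow then consists of isomorphisms, so the system is classical. Hence $\pi(\chi)\geq1/\ell\geq1/C_n$, and \eqref{eq:pichi} gives $\kappa>0$.

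Since $\chi(K+B)=-1$, we have $\psi(p')\geq k(p')\geq\kappa p'$ for all $p'$. The sequence $\psi$ is concave, so all its increments are at least $\kappa$. By \eqref{eq:psi},
$$
\chi(A)\leq\psi(0)\leq\psi(p)-\kappa p\leq k(p)-\kappa p+1=o(p).
$$
Also $1/\tau\geq\kappa p-1$. This proves (3).
\end{proof}

\section{Construction of the invariant volume form}\label{sec:vol}

We now assume that the system has the Painlev\'e property and is primitive and nonclassical. Until the proof of Theorem \ref{thm:main}, we also assume that $X$ is uniruled.

\begin{lem}\label{lem:rc}
The variety $X$ is rationally connected.
\end{lem}

\begin{proof}
Otherwise its maximal rationally connected fibration defines a foliation $S$. The base has pseudoeffective canonical class by \cite{GHS} and \cite{BDPP}. So $\deg_\alpha S\geq0$, and the semi-invariants of $S$ have $\alpha$-degree $0$. This contradicts Lemmas \ref{lem:prim} and \ref{lem:gap}.
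\end{proof}

We fix a small number $\eta>0$. The notation $x\lesssim y$ means $x\leq Cy$, where $C$ depends only on $(F,D,X,A,b)$. In particular, $C$ is independent of $\eta$ and of the choices made below.

\subsection{A degree with positive slopes}

\begin{prop}\label{prop:gamma}
There are data as in Proposition \ref{prop:mmp} and a $c$-controlled degree $\gamma$, with $c\lesssim1$, such that on all sufficiently high good models:
\begin{enumerate}
\item $\gamma(R)\lesssim\eta$ and $\tau\gamma(A)\lesssim\eta$;
\item $\mu_{\max}(\Omega^1)\leq-1/(2n)$ with respect to $\gamma$;
\item there is a big, base point free divisor $L$ with $\gamma(L)\lesssim1$.
\end{enumerate}
\end{prop}

\begin{proof}
We set $\beta=\eta\gamma_0+N\alpha$. We claim that, for $N$ large, $\deg_\beta S\leq-c_1-1$ for all foliations $S$ on all good models. Indeed, suppose that this fails for $S$. Since $\deg_\alpha S\leq0$ and $\deg_{\gamma_0}S\lesssim1$, we get $-\deg_{\gamma_0}S\lesssim1/\eta$ and $-\deg_\alpha S\lesssim1/N$. By Lemma \ref{lem:prim}, $S$ has a semi-invariant $f\notin\K$. It satisfies $\gamma_0(f)\lesssim1/\eta$ and $\alpha(f)\lesssim1/N$. For $N$ large this contradicts Lemma \ref{lem:gap}.

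We fix such an $N\geq1$. Then we take $p$ so large that $N\tau\leq\eta$ and $\tau\chi(A)\leq\eta$. For $\theta\in[0,1]$ we set $\gamma^\theta=\chi+\theta\beta$. These degrees are $c$-controlled with $c\lesssim1$. We have $\gamma_0(R)\lesssim1$ by \eqref{eq:u}, since $\tau p\lesssim1$. We have $\alpha(R)\leq\tau\alpha(A)$ by Proposition \ref{prop:alpha} and \eqref{eq:alphaH}. So every $\gamma^\theta$ satisfies (1). For $\eta$ small it also satisfies $\gamma^\theta(K)\leq-1/2$.

Let $\delta(\theta)$ be the supremum of $\deg_{\gamma^\theta}S$ over all foliations and all good models dominating $X'$ and $Y$. If $\delta(0)<-1/2$, we take $\gamma=\chi$. Then (3) follows from Proposition \ref{prop:mmp} (4). This includes the case $n=1$.

Otherwise $\delta$ is a finite supremum of affine functions on $[0,1]$, so it is continuous. Since $\delta(1)\leq-1$, there is $\theta$ with $\delta(\theta)=-1/2$. We take $\gamma=\gamma^\theta$. Some foliation has $\gamma$-degree greater than $-1$. It has a semi-invariant $f\notin\K$, and $\gamma(f)\lesssim1$. So (3) holds with $L=L_f$.

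In both cases all foliations have $\gamma$-degree at most $-1/2$. Let $\mathcal G$ be the part of the Harder--Narasimhan filtration of the tangent sheaf with slopes at least $1/(2n)$. It is nonzero, since $\gamma(K)\leq-1/2$. It is integrable, since the slopes of $\bigwedge^2\mathcal G$ exceed those of the quotient by $\mathcal G$. If it were a proper subsheaf, its annihilator would be a foliation of degree greater than $-1/2$. This proves (2).
\end{proof}

\subsection{A bounded model}

\begin{lem}\label{lem:bm}
For nef divisors $L_1,\dots,L_n$ we have $L_1\cdots L_n\lesssim\gamma(L_1)\cdots\gamma(L_n)$.
\end{lem}

\begin{proof}
Let $M$ be a divisor on a high model. We filter the trivial bundle $H^0(M)\otimes\cO$ by the order of vanishing at the variable point. The $j$-th graded piece embeds in $\cO(M)\otimes\operatorname{Sym}^j\Omega^1$. Let $r_j$ be its rank. The total degree is $0$, so Proposition \ref{prop:gamma} (2) gives $\sum_jr_j(\gamma(M)-j/(2n))\geq0$. Hence the indices $j\leq4n\gamma(M)$ account for at least half of $h^0(M)$. So $h^0(M)\leq C_n(1+\gamma(M))^n$, and $\vol(M)\leq C_n\gamma(M)^n$. We apply this to $\sum L_i/(\gamma(L_i)+\epsilon)$ and let $\epsilon\to0$.
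\end{proof}

We recall a consequence of Koll\'ar's vanishing theorem \cite{Kol}. If $\phi$ is a generically finite morphism from a smooth projective $d$-fold onto $\mathbb P^d$, then $\phi_*\omega\otimes\cO(d+1)$ is globally generated. So, for $M$ big and base point free, $K+(d+1)M$ has a nonzero section and $|K+(d+2)M|$ is birational.

We apply this to $L$. Since $\gamma(K)\leq0$, the moving part of $K+(n+2)L$ has $\gamma$-degree $\lesssim1$. By Lemma \ref{lem:bm}, a general subsystem maps $X$ birationally onto a hypersurface of bounded degree in $\mathbb P^{n+1}$. We resolve these hypersurfaces in a bounded family. This gives a model $Y_1$ with a very ample divisor $G$ such that
$$
\gamma(G)\lesssim1,\qquad G^n\lesssim1 .
$$
For a prime divisor $E$ on $Y_1$ we write $\deg E=E\cdot G^{n-1}$, and we set $\|\sum c_iE_i\|=\sum|c_i|\deg E_i$. For a subspace $W\ni1$, or a function, $\deg W$ denotes the degree of its divisor of poles on $Y_1$. An effective divisor of degree $d$ is contained in a member of $|dG|$. Together with Lemma \ref{lem:bm}, this gives
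\begin{equation}\label{eq:compare}
\deg W\lesssim\gamma(W)\lesssim\deg W,\qquad\alpha(W)\leq\alpha(G)\deg W .
\end{equation}

\begin{lem}\label{lem:Y1}
\begin{enumerate}
\item On $Y_1$ we have $\sum_E\pi(E)\deg E\lesssim1$.
\item Let $\Gamma$ be a reduced divisor on $Y_1$, and let $\Gamma'$ be its strict transform on a higher model. Then $\|\Gamma\|\lesssim\gamma(\Gamma')+1$.
\item There is $\delta_0>0$, independent of $\eta$, with the following property. An integral divisor on $Y_1$ which is numerically equivalent to a $\Q$-divisor $\Xi$ with $\|\Xi\|<\delta_0$ is principal.
\end{enumerate}
\end{lem}

\begin{proof}
(1) General ratios $y_1,\dots,y_n$ of sections of $G$ are \'etale coordinates at the generic points of all polar divisors. So $\pi(E)$ is the largest pole order of the $Dy_i$ along $E$. We have $\gamma(Dy_i)\lesssim1$, and we apply \eqref{eq:compare}.

(2) Passing to a higher model does not increase $\gamma(\Gamma')$. So we may assume that the components of $\Gamma'$ are smooth and disjoint. Set $M=K+(n+1)G$. The restriction of $M+\Gamma'$ to each component has a nonzero section. By Kawamata--Viehweg vanishing, these sections extend to a section of $M+\Gamma'$. We divide it by a nonzero section of $M$ and by the equation of $\Gamma'$. This gives a function $f$ with a pole along each component of $\Gamma$. Moreover $\gamma(f)\leq\gamma(M+\Gamma')\lesssim\gamma(\Gamma')+1$. We apply \eqref{eq:compare} again.

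(3) For distinct prime divisors, a general cone over $E$ shows that $0\leq E\cdot E'\cdot G^{n-2}\leq\deg E\deg E'$. This cone cuts out $E$ with multiplicity one, so $|E^2\cdot G^{n-2}|\leq G^n(\deg E)^2$. For $\delta_0$ small, the integers $\Xi\cdot G^{n-1}$ and, if $n\geq2$, $\Xi^2\cdot G^{n-2}$ therefore vanish. The Hodge index theorem gives $\Xi\equiv0$. On the rationally connected variety $Y_1$, a numerically trivial integral divisor is principal.
\end{proof}

\subsection{The volume form}

\begin{thm}\label{thm:main}
Under the assumptions of Theorem \ref{thmA}, there is a nonzero rational pluricanonical form $\sigma$ with $\mathcal L\sigma/\sigma\in\K$. It is unique up to powers and factors in $\K$. If $X$ is uniruled, then it is rationally connected.
\end{thm}

\begin{proof}
The last assertion is Lemma \ref{lem:rc}. If $f$ is a ratio of suitable powers of two such forms, then $Df/f\in\K$. For $n\geq2$, Lemma \ref{lem:prim} gives $f\in\K$. For $n=1$, a nonconstant $f$ would make the flow algebraic, hence rational. This proves uniqueness.

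Suppose that $X$ has a nonzero regular pluricanonical form $\sigma$. Then Proposition \ref{prop:alpha} gives $\alpha(\mathcal L\sigma/\sigma)=0$, and Lemma \ref{lem:gap} gives $\mathcal L\sigma/\sigma\in\K$. From now on $X$ is uniruled.

\emph{Step 1: the divisor of $\sigma_1$ on $Y_1$.} For $s>0$, let $\Gamma_s$ be the sum of the prime divisors of $Y_1$ whose coefficient in $R$ exceeds $s$. On a high good model we have $\int_0^\infty\gamma(\Gamma_s')\,ds\leq\gamma(R)\lesssim\eta$. So Lemma \ref{lem:Y1} (2) gives
$$
\int_0^\eta\|\Gamma_s\|\,ds\lesssim\eta,\qquad\|\Gamma_\eta\|\lesssim1 .
$$
The divisors $B$ and $H-A$ are supported on polar divisors. Also $\tau\deg V\lesssim\tau\gamma(A)\lesssim\eta$. Let $E_1,\dots,E_r$ be the components of $\Gamma_\eta$ together with the polar divisors of $Y_1$. Then on $Y_1$ we have
$$
\frac1q\dv\sigma_1=\sum_{i=1}^rc_iE_i+\Xi_1,\qquad\sum_i\deg E_i\lesssim1,\qquad\|\Xi_1\|\lesssim\eta .
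$$
In particular $r\leq r_0$, where $r_0$ is independent of $\eta$.

\emph{Step 2: rational approximation.} Let $Q$ be a large integer. By Dirichlet's theorem there are integers $1\leq m\leq Q^{r_0}$ and $n_i$ with $|mc_i-n_i|\leq1/Q$. We set
$$
\Xi=\frac mq\dv\sigma_1-\sum_in_iE_i,\qquad\epsilon=Q^{-1}+Q^{r_0}\eta .
$$
Then $\|\Xi\|\lesssim\epsilon$. Choosing first $Q$ and then $\eta$, we can make $\epsilon$ as small as we wish. The integral divisor $mK_{Y_1}-\sum n_iE_i$ is numerically equivalent to $\Xi$. By Lemma \ref{lem:Y1} (3), there is an $m$-canonical form $\sigma$ whose divisor on $Y_1$ is $\sum n_iE_i$. We set $f=\mathcal L\sigma/\sigma$.

\emph{Step 3: the $\alpha$-degree of $f$.} The function $\sigma_1^m/\sigma^q$ has divisor $q\Xi$ on $Y_1$. By \eqref{eq:compare}, its $\alpha$-degree is $\lesssim q\epsilon\,\alpha(G)$. By Proposition \ref{prop:alpha} (2), \eqref{eq:alphaH} and \eqref{eq:compare},
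$$
\mathrm h(1,\hat\sigma_1)\leq q\tau\alpha(H)\leq q\tau\alpha(V)\leq q\tau\,\alpha(G)\deg V\lesssim q\eta\,\alpha(G).
$$
Hence $q\,\mathrm h(1,\hat\sigma)\lesssim q(\epsilon+m\eta)\alpha(G)$. Proposition \ref{prop:alpha} (3) now gives
\begin{equation}\label{eq:final}
\alpha(f)\lesssim\epsilon\,\alpha(G).
\end{equation}

\emph{Step 4: the gap.} In local coordinates on $Y_1$, write $\sigma=h\,(dy_1\wedge\dots\wedge dy_n)^m$. Then
$$
f=\frac{Dh}h+m\sum_i\frac{\partial(Dy_i)}{\partial y_i}.
$$
So $f$ has poles only along the $E_i$, of order at most $\pi(E_i)+1$. Hence $\deg f\lesssim1$, independently of $m$. Suppose that $f\notin\K$. Then $\gamma(L_f)\lesssim1$, and $G\cdot L_f^{n-1}\lesssim1$ by Lemma \ref{lem:bm}. Lemma \ref{lem:gap} gives $\alpha(G)\lesssim\alpha(f)$. We have $\alpha(G)>0$, since $G$ is big and $\alpha(A)>0$. For $\epsilon$ small this contradicts \eqref{eq:final}. So $f\in\K$.
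\end{proof}

\section{Jacobi multipliers and examples}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thmB}]
Here $X$ is rational. We write $\sigma=h\,(dx_1\wedge\dots\wedge dx_n)^m$ with $h\in\K(x)$. Theorem \ref{thmA} reads
$$
\frac{Dh}h+m\sum_i\frac{\partial R_i}{\partial x_i}=c(t).
$$
So $M=e^{-\int c/m}h^{1/m}$ is a last multiplier. If the $R_i$ are polynomials, then $Dh/h$ is a polynomial. Hence every irreducible factor $P$ of the numerator or the denominator of $h$ divides $DP$. If there is no invariant hypersurface, then $h\in\K$.
\end{proof}

\begin{remark}
Let $E$ be a prime divisor, on any model, along which $D$ is regular and not tangent. Such divisors parametrize the movable poles, and they are the ones added in Okamoto's construction. The form $\sigma$ has neither a zero nor a pole along $E$, since otherwise $\mathcal L\sigma/\sigma$ would have a pole there. So on any space of initial conditions, the divisor of $\sigma$ consists of invariant hypersurfaces. If there are none, the canonical bundle of this space is torsion. This extends to all orders the basic property of the open part of an Okamoto--Painlev\'e pair \cite{STT}.
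\end{remark}

\begin{remark}
Neither exception in Theorem \ref{thmA} can be omitted. The Riccati equation $y'=y^2+t$ is primitive and classical. It has no form $\sigma$, since the divisor of $\sigma$ would give an algebraic solution. The system $x'=0$, $y'=y^2+t+x$ has the Painlev\'e property and is imprimitive and nonclassical. It has no form $\sigma$ for the same reason. On the other hand, the first and the sixth Painlev\'e equations preserve an area form. Apart from the Picard case, their Malgrange groupoids are as large as this allows \cite{Cas}, \cite{CL}. So in order two one cannot expect any further invariant.
\end{remark}

\end{document}
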